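# Exact Space Exponents for Multi-Pass Streaming: Constraint Satisfaction and Parameter Estimation via Seed Counting

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the **space needed to approximate any constraint satisfaction problem (CSP) in any fixed number of streaming passes**. For every CSP and every number of passes $p$, we give combinatorially defined thresholds $\alpha_{p,1}\le\alpha_{p,2}\le\cdots$. Every ratio below $\alpha_{p,t}$ is achievable in $p$ passes and $\widetilde O(n^{1-1/t})$ space. Every ratio above it requires $\Omega(n^{1-1/(t+1)})$ space in $p$ passes. Away from these thresholds, the only sublinear space exponents are therefore $0,\frac12,\frac23,\frac34,\ldots$

The same method applies to bounded-degree graphs. It gives the exact $p$-pass exponent for counting any connected subgraph. For every additive Lipschitz parameter and every space exponent, it also characterizes the number of passes, up to a factor proportional to the degree and a small additive term.

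The main ingredient is a lower bound for **noisy gap pattern counting**, which replaces the short and long cycles of [Verbin, Yu; SODA 2011] and [Assadi, N; STOC 2021] by an arbitrary pair of hypergraphs. Informally, if sampling edges and exploring from them cannot tell the two apart, then no algorithm with the same passes and comparable space can.

## 1 Introduction

Suppose the edges of a graph, or the constraints of a CSP, arrive in a stream that we may read $p$ times. There is one obvious way to use a small memory: sample some edges, store the edges that go by and touch those already stored, and extrapolate from the pieces collected. Can any algorithm do substantially better? And how much space does a given accuracy cost with exactly $p$ passes?

Verbin and Yu [VY11] addressed these questions for one pass by showing that short cycles are hard to distinguish from long ones. Following [AKSY20], Assadi and N [AN21] proved that a noisy version of this problem, with cycle length $k$, needs $n^{1-O(p/k)}$ space in $p$ passes. This gives $n^{1-O(\varepsilon p)}$ lower bounds for many $(1+\varepsilon)$-approximation problems. The constant in the exponent was left open, and each application needs a reduction from cycles, which need not be its hardest instances.

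For CSPs, recent work has located the boundary of sublinear space at the integrality ratio $\alpha_{\rm LP}$ of the basic linear program. Any smaller ratio is achievable in constantly many passes and logarithmic space [FMW26a], or in one pass and $n^{1-\Omega(1)}$ space [ABF26]. Any larger ratio needs $n\cdot2^{-O(p)}$ space [FMW26b]; see also [STV26] for one pass.

Much less is known below $\alpha_{\rm LP}$, where passes and space can be traded. For sketching algorithms, there is a dichotomy between polylogarithmic and $\sqrt n$ space [CGSV24]. For Max-DiCut in one pass, $4/9$ is the limit of $o(\sqrt n)$ space [CGV20], while $\widetilde O(\sqrt n)$ space gives more than $0.48$ [SSSV23]. Singer [Sin25] suggests that a whole hierarchy may lie beyond.

We show that **sampling and exploring attains the optimal space exponent for every CSP and every fixed number of passes**, and we prove a counterpart for graph parameters.

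### 1.1 Gap Counting Beyond Cycles

A *pattern* is a connected hypergraph whose edges carry time stamps. Its *seed number* is the fewest edges we must be handed in order to collect all of it in $p$ passes, when an edge can be picked up only if it touches one we already hold. Suppose a stream contains $\Theta(n)$ copies of a pattern with seed number $t$. Then about $n^{1-1/t}$ samples are needed before all seeds of some copy are hit.

> **Result 1.** Let $H_0,H_1$ be time-stamped hypergraphs containing equally many copies of every pattern with seed number at most $t$. Distinguishing $N$ copies of $H_0$ from $N$ copies of $H_1$, in the presence of an arbitrarily small constant fraction of noise, requires $\Omega(N^{1-1/(t+1)})$ space in $p$ passes.

For example, take two $k$-cycles and one $2k$-cycle, with $k$ even and stamps alternating between 1 and 2. One seed accounts for at most $4p-1$ edges, so the bound is $\Omega(N^{1-(4p-1)/k})$. This is the tradeoff of [AN21] with an explicit constant, though with a different kind of noise.

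### 1.2 The Space Exponent of Every CSP

Let $\alpha_{p,t}$ be the infimum of the ratio between the optima of two instances that satisfy the hypothesis of Result 1. Our main result is that these pairs are the only obstruction, even for instances of unbounded degree in arbitrary order.

> **Result 2.** For every CSP, all $p,t\ge1$ and every $\varepsilon>0$:
> - ratio $\alpha_{p,t}-\varepsilon$ is achievable in $p$ passes and $\widetilde O(n^{1-1/t})$ space;
> - ratio $\alpha_{p,t}+\varepsilon$ requires $\Omega(n^{1-1/(t+1)})$ space in $p$ passes.

Together with [ABF26, FMW26b], this gives $\sup_t\alpha_{p,t}=\alpha_{\rm LP}$. So for every ratio $\alpha<\alpha_{\rm LP}$ other than the thresholds, the $p$-pass space complexity is $\widetilde\Theta(n^{1-1/t})$, where $t$ is the least integer with $\alpha<\alpha_{p,t}$. In particular, any $p$-pass algorithm with $o(\sqrt n)$ space can be replaced by one with $p$ passes and polylogarithmic space, at an arbitrarily small loss in the ratio.

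### 1.3 Space-Pass Tradeoffs for Graph Parameters

> **Result 3.** Consider graphs of constant maximum degree $\Delta$ and additive error $\varepsilon n$.
> - For small $\varepsilon$, counting a connected subgraph $H$ in $p$ passes takes $\widetilde\Theta(n^{1-1/t})$ space, where $t$ is the largest seed number of an ordering of $H$.
> - Fix any additive Lipschitz parameter and any space exponent in $[1-\frac1t,\,1-\frac1{t+1})$. The optimal number of passes is the least radius at which the statistics of unions of $t$ balls determine the parameter. This holds up to a factor $O(\Delta)$, an additive $O(\log(\Delta/\varepsilon))$, and a factor 2 in $\varepsilon$.

The second part covers matching size, maximum cut, maximum acyclic subgraph, the number of components, and the distance to bipartiteness or cycle-freeness. It also holds within planar graphs. Appendix B compares our techniques with earlier ones.

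## 2 Notation and Preliminaries

**Notation.** An *edge* is a tuple of $a$ distinct vertices with a label from a fixed finite set. In an undirected graph it is an unordered pair. A *hypergraph* is a multiset of edges, and a *subgraph* is a subset of them. Edges are *adjacent* if they share a vertex, and distances between edges refer to this adjacency. We write $\#F(G)$ for the number of subgraphs of $G$ isomorphic to $F$.

The numbers $a,p,t$, all patterns, and all accuracy parameters are constants. The letter $C$ denotes a constant that depends on them and may change between occurrences. The notation $\widetilde O$ hides a factor $\log^{C}n$.

**Streaming algorithms.** Vertices have names in $[n]$, and there are at most $\mathrm{poly}(n)$ edges. They arrive in the same adversarial order in each pass. The algorithm keeps $s$ bits between edges, has unbounded computation and a free read-only random string, and must succeed with probability $2/3$.

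**Definition 2.1 (Patterns and seeds).** A *stamped* hypergraph gives each edge $e$ a positive integer $c(e)$, distinct for adjacent edges. A *pattern* is a nonempty connected stamped hypergraph, up to isomorphisms that preserve labels and stamps.

A *schedule* assigns each edge a pass $\sigma(e)\in[p]$. Write $e\prec e'$ if $(\sigma(e),c(e))$ is lexicographically smaller than $(\sigma(e'),c(e'))$. A *seed* is an edge that precedes all edges adjacent to it. We let $\mathrm{seed}_p(F)$ be the minimum number of seeds over all schedules of $F$.

Every edge ends a *chain* $e_0\prec e_1\prec\cdots$ of consecutively adjacent edges that starts at a seed. If all stamps lie in $[K]$, then degrees are at most $K$ and chains have at most $pK$ edges. So only finitely many patterns with stamps in $[K]$ have seed number at most $t$.

**Definition 2.2 (Mixtures).** A *mixture* is a finite nonnegative real combination $z$ of patterns. A stamped hypergraph $G$ gives the mixture $[G]$, the sum of its components. Quantities that add over components, such as $\#F$ and $|V|$, extend linearly. We write $z_0\equiv_{p,t}z_1$ if $\#F(z_0)=\#F(z_1)$ whenever $\mathrm{seed}_p(F)\le t$.

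Define the signed combination $\partial F=\sum_{A\subseteq F}(-1)^{|F\setminus A|}[A]$.

**Fact 2.3.**

1. Every mixture satisfies $z=\sum_F\#F(z)\,\partial F$, with the sum over patterns.
2. For patterns $F,F'$, the count $\#F'(\partial F)$ is 1 if $F=F'$ and 0 otherwise.
3. Let $\mathcal P$ be a finite set of patterns whose counts in $z_0$ and $z_1$ differ by at most $\delta$. These counts can be made equal by adding to each side a mixture of subgraphs of members of $\mathcal P$, with $O_{\mathcal P}(\delta)$ edges.

The same statements hold without stamps.

*Proof.* Inclusion–exclusion gives $[G]=\sum_{B\subseteq G}\partial B$. If $B$ is empty or disconnected, then $\partial B=0$, because $[A]$ adds over the components of $B$. This proves (1). A subgraph $B\cong F'$ of $F$ contributes $\sum_{B\subseteq A\subseteq F}(-1)^{|F\setminus A|}=\mathbf 1[B=F]$, which proves (2). For (3), write $\sum_{F\in\mathcal P}(\#F(z_1)-\#F(z_0))\,\partial F=r_0-r_1$ with $r_0,r_1$ its positive and negative parts, and add $r_b$ to $z_b$. ∎

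## 3 The Lower Bound for Noisy Gap Pattern Counting

**Definition 3.1 (Noisy Gap Pattern Counting, NGP).** Fix mixtures $z_0,z_1$ and $\eta>0$, and let $n\ge N(\max_b|V(z_b)|+\eta)$. For some $b\in\{0,1\}$, the input consists of $\lfloor Nz_b(F)\rfloor$ vertex-disjoint copies of each pattern $F$, together with vertex-disjoint *noise* of at most $\eta N$ edges. Stamps are not part of the input. The goal is to find $b$.

The following theorem formalizes Result 1.

**Theorem 1.** *If $z_0\equiv_{p,t}z_1$, then for every $\eta>0$, every $p$-pass algorithm for NGP needs $\Omega(N^{1-1/(t+1)})$ space. This holds even if the noise has maximum degree at most that of the patterns, is a simple graph when they are, and is planar when they are.*

Fix an algorithm with space $s$. To run it on a stamped hypergraph $G$, we name the vertices by a uniformly random injection into $[n]$ and sort the edges by stamp, breaking ties uniformly at random. Let $\Phi(G)$ be the probability that it outputs 1.

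### 3.1 A Hard Distribution for a Single Pattern

Let $F$ be a pattern with vertex set $V$, maximum degree $\Delta$, and $k\ge2$ edges whose stamps are all distinct. A *matching* in $[w]^e$ is a set of $w$ tuples that uses every value once in each coordinate. Let $W$ be a large integer.

> **Distribution 1.** The vertex set is $V\times[2W]$.
> 1. Choose *planted copies* $y^1,\ldots,y^W\in[2W]^V$ uniformly, subject to being pairwise different in each coordinate.
> 2. Independently for each $e\in F$, choose a uniform matching $\pi_e$ in $[2W]^e$ that contains every $y^i|_e$.
> 3. Make the tuples $y^i|_e$ *active*. Make each other tuple active independently with probability $\gamma=1/(2\Delta)$.
> 4. Choose independent uniform vectors $x_e\in\{\pm1\}^{2W}$. These give signs to the tuples of $\pi_e$, indexed by their first coordinates.
>
> Every active tuple of $\pi_e$ with sign $+1$ becomes an edge, with the label and stamp of $e$.

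Let $R_F$ be a sample with its first planted copy removed. It will be part of the noise.

**Claim 3.2.** *$R_F$ has maximum degree at most $\Delta$ and is simple if $F$ is. If $F$ is a planar graph, then $R_F$ is planar with probability $1-O(1/W)$.*

*Proof.* Only planarity needs an argument. The planted components are subgraphs of $F$. Any other nonplanar component has two independent cycles, so it contains a path together with two more edges among the vertices of that path.

The unplanted part has $O(W2^{-j})$ paths of length $j$ in expectation. Given one with $j\le W/2$, two further edges appear with probability $O(j^4/W^2)$. Summing over $j$ gives $O(1/W)$. ∎

Let $F^+$ and $F^-$ be uniformly random subgraphs of $F$ that omit an even and an odd number of edges, respectively. Then $\partial F=2^{k-1}(\mathbb E[F^+]-\mathbb E[F^-])$. Define
$$\mathrm{adv}(F)=\sup_G\big|\mathbb E\,\Phi(G\sqcup R_F\sqcup F^+)-\mathbb E\,\Phi(G\sqcup R_F\sqcup F^-)\big|,$$
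where $G$ ranges over stamped hypergraphs with at most $n-2W|V|$ vertices.

### 3.2 The High Level Plan

**Step one: reducing to a single swap.** By Fact 2.3, $z_1-z_0$ is a combination of terms $\partial F$ with $\mathrm{seed}_p(F)>t$. Using the noise as a supply of spare components, we turn one input into the other by $O(N)$ swaps between $F^-$ and $F^+$. It remains to show that $\mathrm{adv}(F)\ll1/W$.

**Step two: passing to squared biases.** A swap fixes the product of the signs on one planted copy. An algorithm can learn a bias of about $\sqrt{s/W}$ on every sign, so adding the absolute contributions of the copies loses too much. A martingale argument shows that these contributions cancel, leaving only products of *squared* biases.

**Step three: counting discovered copies.** The squared biases on each matching sum to about $s$, so they behave like a list of $s$ stored edges. We show that such lists contain a whole planted copy with probability about $(s/W)^{\mathrm{seed}_p(F)}$ at most.

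### 3.3 Step One: Reducing to a Single Swap

**Lemma 3.3.** *Let $W=\lfloor\eta'N\rfloor$ for a small enough constant $\eta'>0$. There is a finite set $\mathcal B$ of patterns, each with distinct stamps and seed number greater than $t$, such that any algorithm for NGP has $\max_{F\in\mathcal B}\mathrm{adv}(F)=\Omega(1/W)$.*

*Proof.* We first make the stamps within each pattern distinct. Let $Q$ bound the number of edges in the patterns of $z_0,z_1$. Replace each pattern by the uniform mixture of its refinements, where a refinement has stamps $Q\,c(e)+\iota(e)$ for an injection $\iota$ from the edges to $[Q]$.

Adjacent edges keep their order in every schedule, so seed numbers do not change. A uniform injection restricts to a uniform injection on each subgraph. Hence the count of a refined pattern is a fixed multiple of the count of its original, and $z_0\equiv_{p,t}z_1$ still holds.

Let $\mathcal T$ be the set of all patterns that occur as subgraphs in $z_0$ or $z_1$. Let $\mathcal B\subseteq\mathcal T$ consist of those with seed number greater than $t$. By Fact 2.3,
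$$z_1-z_0=\sum_{F\in\mathcal B}c_F\,\partial F$$
for some reals $c_F$.

For an integer vector $z\ge0$ indexed by $\mathcal T$, let $G(z)$ be the corresponding disjoint union. Let $\zeta$ be uniform in $\{0,\ldots,W-1\}^{\mathcal T}$. For real $z\ge0$, put
$$\Psi(z)=\mathbb E\,\Phi\Big(G(\lceil z\rceil+\zeta)\sqcup\bigsqcup_{F\in\mathcal B}R_F\Big).$$
Shifting one coordinate of $\zeta$ by 1 changes its distribution by $1/W$ in total variation. Therefore
$$|\Psi(z)-\Psi(z')|\le(\|z-z'\|_1+|\mathcal T|)/W.\tag{1}$$

Fix $F\in\mathcal B$ and let $\mu^\pm=\mathbb E[F^\pm]$. A sum of $\ell$ independent samples of $[F^\pm]$ has expected distance $O(\sqrt\ell)$ from $\ell\mu^\pm$. So we can pass from $z'+\ell\mu^-$ to $z'+\ell\mu^+$ as follows: apply (1) to replace $\ell\mu^-$ by samples, swap the samples one at a time, and apply (1) again.

Taking $\ell$ to be $2^{k-1}|\lambda|$ rounded to an integer, we obtain, for real $\lambda$ of either sign,
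$$|\Psi(z+\lambda\,\partial F)-\Psi(z)|\le C(|\lambda|+1)\,\mathrm{adv}(F)+C(\sqrt{|\lambda|}+1)/W,\tag{2}$$
provided that every coordinate of $z$ is at least $C(|\lambda|+1)$.

Now move from $Nz_0+W\mathbf 1$ to $Nz_1+W\mathbf 1$ in $L$ rounds. Each round adds $(N/L)c_F\,\partial F$ for every $F\in\mathcal B$ in turn. Between rounds, the current point is $W\mathbf 1$ plus $N$ times a convex combination of $z_0$ and $z_1$. Within a round it moves by $O(N/L)$. For a large enough constant $L$, all coordinates stay above $W/2$ and (2) always applies. For small $\eta'$, all hybrids fit within $n$ names. Thus
$$|\Psi(Nz_0+W\mathbf 1)-\Psi(Nz_1+W\mathbf 1)|\le CN\max_{F\in\mathcal B}\mathrm{adv}(F)+O(N^{-1/2}).$$

The two endpoints are inputs to NGP with answers 0 and 1, since everything beyond the required copies has $O(W)\le\eta N$ edges. By Claim 3.2, their noise is as described in Theorem 1 with probability $1-o(1)$. So the left side is at least $1/3-o(1)$. ∎

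### 3.4 Step Two: Passing to Squared Biases

Fix $F\in\mathcal B$ and a hypergraph $G$. We give each edge $e\in F$ a player, who holds $\pi_e$, its activity flags, and $x_e$.

The players simulate the algorithm on the union of $G$ and a sample of Distribution 1. Vertex names, tie-breaking priorities for all potential edges, and the algorithm's coins are public. In each pass the players speak in stamp order. Each processes her own edges and the surrounding edges of $G$, then writes the memory state on a blackboard. By averaging, we may fix the public randomness.

There are $pk$ messages. Let $e(r)$ be the speaker at time $r$, and let $\Pi_{\le r}$ be the transcript up to that time. The full transcript, including the output, has at most
$$S:=pks+1+\lceil\log_2W\rceil$$
bits. We may assume $S\le W$, since otherwise Theorem 1 holds.

Call a random variable $Y\ge0$ *light* if $\mathbb E\exp(Y/C)\le\exp(CS)$. Fact A.1 lists what we need about this notion. In particular, a light variable is $O(S)$ except with *negligible* probability, meaning at most $W^{-C'}$ for a constant $C'$ of our choice. All quantities below are at most $W^{O(1)}$, so we can make the total contribution of negligible events at most $W^{-t-1}$.

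**Notes.** Let $\mathcal L$ consist of all planted copies, matchings and flags. By the rectangle property, the vectors $x_e$ are independent given $(\mathcal L,\Pi_{\le r})$. The conditional law of $x_e$ depends only on that player's matching and flags and on the transcript up to her latest message.

After speaking at time $r$, player $e=e(r)$ writes a private *note*, which is used only in the analysis. Let $v_1,\ldots,v_S$ be top orthonormal eigenvectors, chosen by a fixed rule, of
$$\Sigma_r=\mathbb E[x_ex_e^{\mathsf T}\mid\mathcal L,\Pi_{\le r}],$$
and let $P_r$ be the projection onto their span. Using private coins, she rounds each $\langle v_i,x_e\rangle$ up or down to an integer $g_i$, independently and without bias. Put $\hat x_r=\sum_ig_iv_i$. The note is $g$ if $\|g\|_1\le CS$, and $\bot$ otherwise. There are $2^{O(S)}$ possible notes.

Given $\mathcal L$, there are at most $2^S$ choices of $P_r$. So $\|P_rx_e\|^2$ and its conditional expectation $\mathrm{tr}(P_r\Sigma_r)$ are light. We also have $\|g\|_1\le S+\sqrt S\,\|P_rx_e\|$. Hence, except with negligible probability,
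$$\text{the note is not }\bot,\quad\text{and}\quad\|(I-P_r)\Sigma_r\|_{\rm op}\le\mathrm{tr}(P_r\Sigma_r)/S\le C.\tag{3}$$

**Biases.** Let $\mathcal F_r$ consist of $\mathcal L$ and all messages and notes up to time $r$. Let $b_e^r=\mathbb E[x_e\mid\mathcal F_r]$. Given $\mathcal L$ and the transcript, each note depends only on its author's signs and coins. So the vectors $x_e$ remain independent given $\mathcal F_r$. Moreover, $b_e^r$ is determined by player $e$'s input, her coins, and the transcript up to her latest message.

For any fixed matchings and flags,
$$\|b_e^r\|^2\text{ is light.}\tag{4}$$
Indeed, the projection $P$ onto the span of $b_e^r$ takes $2^{O(S)}$ values, and $\|b_e^r\|^2\le\mathbb E[\|Px_e\|^2\mid\mathcal F_r]$.

We write $x_e(y)$ and $b_e^r(y)$ for the coordinates belonging to the tuple $y|_e$.

**Lemma 3.4.** *Suppose that $\mathbb E\prod_{e\ne e(r)}b_e^{r-1}(y^i)^2\le\delta$ for every such protocol and all $r,i$, where $\delta\ge W^{-t-1}$. Then $\mathrm{adv}(F)\le C\sqrt{\delta/W}$.*

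*Proof.* Let $Z=\sum_{i\le W}\prod_ex_e(y^i)$, and let
$$Z_r=\mathbb E[Z\mid\mathcal F_r]=\sum_i\prod_eb_e^r(y^i).$$
Choose a uniform $i$ and condition on $\prod_ex_e(y^i)=\pm1$. This multiplies the density of Distribution 1 by $1\pm Z/W$. Up to isomorphism, the resulting hypergraph is distributed as $R_F\sqcup F^\pm$. The two acceptance probabilities therefore differ by at most $\frac2W\mathbb E|Z_{pk}|$.

Since $(Z_r)$ is a martingale with $Z_0=0$ and constantly many steps, it suffices to prove $\mathbb E(Z_r-Z_{r-1})^2\le CW\delta$.

Let $e=e(r)$. Define $u\in\mathbb R^{2W}$ to be $\prod_{e'\ne e}b_{e'}^{r-1}(y^i)$ at the coordinate of $y^i|_e$, and zero at unplanted coordinates. Then $\mathbb E\|u\|^2\le W\delta$, and
$$Z_r-Z_{r-1}=\mathbb E[\langle u,x_e\rangle\mid\mathcal F_r]-\mathbb E[\langle u,x_e\rangle\mid\mathcal F_{r-1}].$$
The second moment of this difference is at most the mean squared error of any $\mathcal F_{r-1}$-measurable prediction of $\langle u,x_e\rangle$.

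If $r$ is the player's first turn, predict 0. The error is $\mathbb E\|u\|^2$. Otherwise, let $r'$ be her previous turn. Predict $\langle u,\hat x_{r'}\rangle$, or 0 in the negligible event that the note was $\bot$.

To bound the error, condition on $\mathcal L$, $\Pi_{<r}$, and the notes written so far by the *other* players. This fixes $u$. It leaves $x_e$ with second-moment matrix $\Sigma_{r'}$, and leaves her coins independent. Now $x_e-\hat x_{r'}$ is $(I-P_{r'})x_e$ plus a rounding error, which given $x_e$ has mean zero and covariance at most $I/4$. So the conditional expectation of $\langle u,x_e-\hat x_{r'}\rangle^2$ is at most
$$\big(\|(I-P_{r'})\Sigma_{r'}\|_{\rm op}+\tfrac14\big)\|u\|^2.$$
The claim follows from (3). ∎

### 3.5 Step Three: Counting Discovered Copies

**Lemma 3.5.** *For all $r$ and $i$, we have $\mathbb E\prod_{e\ne e(r)}b_e^{r-1}(y^i)^2\le C(S/W)^{t+1}$.*

*Proof.* If some player other than $e(r)$ has not spoken before time $r$, the product is zero. So assume they all have.

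**Passing to independent inputs.** Fix all planted copies except $y=y^i$. Rename the unused values in each coordinate as $[w]$, where $w=W+1$. From now on, $\pi_e$ denotes the part of the matching on these values.

Let $\nu$ be the distribution in which these matchings are independent and uniform, their tuples are active independently with probability $\gamma$, and all signs are uniform. Under $\nu$ the players' inputs are independent. The true distribution is obtained by choosing $y\in[w]^V$ uniformly and conditioning $\nu$ on every $y|_e$ being an active tuple of $\pi_e$. This event has probability $\gamma^kw^{-k(a-1)}$.

For $\tau\in\pi_e$, put $\omega_e(\tau)=b_e^{r-1}(\tau)^2$ if $e\ne e(r)$, and $\omega_e(\tau)=1$ if $e=e(r)$. We regard these as fixed functions of the player's input, her coins, and the transcript. The expectation in the lemma is at most
$$\gamma^{-k}\,w^{k(a-1)-|V|}\cdot\mathbb E_\nu\sum_{y\in[w]^V}\prod_e\mathbf 1[y|_e\in\pi_e]\,\omega_e(y|_e).\tag{5}$$
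All probabilities below are under $\nu$.

**Discovery times.** Consider a time $j<r$ with speaker $e$, and a set $U\subseteq e$ with $|U|\ge2$. Rank the elements of $[w]^U$ by their probability of lying in $\pi_e|_U$ given $\Pi_{\le j}$. Call the top $Sw^{|U|-1}$ of them *heavy at time $j$*.

By Fact A.1, the number of heavy elements in $\pi_e|_U$ is light, and so is its conditional expectation given $\Pi_{\le j}$. Thus, outside a negligible set of transcripts, the heavy elements have total probability at most $CS$. Every other element then has probability at most $Cw^{1-|U|}$.

A tuple $\tau\in\pi_e$ is *discovered*, with weight 1, at the first turn $j<r$ of player $e$ at which some restriction $\tau|_U$ is heavy. If there is no such turn, it is discovered at her last turn $j\le r$, with weight $\omega_e(\tau)$. In both cases its weight is at least $\omega_e(\tau)$. We use three properties.

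- **(a)** The tuples discovered at a time $j<r$, and their weights, are determined by $\Pi_{\le j}$ and the speaker's input and coins.
- **(b)** The total weight discovered at a time $j<r$ is at most $CS$, except with negligible probability. This follows from the count of heavy elements and from (4).
- **(c)** Let $j\le r$, let $U\subseteq e(j)$ with $|U|\ge2$, and let $\tau'\in[w]^U$. Condition on $\Pi_{<j}$ and on the other players' inputs and coins. Outside a negligible set of transcripts, an extension of $\tau'$ is discovered at time $j$ with probability at most $Cw^{1-|U|}$.

To see (c), note that by the rectangle property the speaker's matching has the same conditional law as after her previous turn. If $\tau'$ was heavy then, any extension was discovered before time $j$. Otherwise the bound for non-heavy elements applies. At her first turn, the matching is uniform.

**Counting.** Split the sum in (5) according to the discovery times $(j_e)_{e\in F}$ of the tuples $y|_e$. There are constantly many choices. Each choice is a schedule of $F$, so it has at least $t+1$ seeds.

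Fix one, and list the edges as $f_1\prec\cdots\prec f_k$. Let $U_l=f_l\cap(f_1\cup\cdots\cup f_{l-1})$. Consider the assignments $y\in[w]^{f_1\cup\cdots\cup f_l}$ whose first $l$ tuples are discovered at their scheduled times. Let $X_l$ be the sum, over these assignments, of the product of the $l$ weights, with $X_0=1$. Up to negligible terms, there are three cases.

- If $U_l=\emptyset$, then $f_l$ is a seed. Its time is less than $r$, because an edge with time $r$ comes last, and $F$ is connected with $k\ge2$. By (b), $\mathbb EX_l\le CS\,\mathbb EX_{l-1}$.
- If $|U_l|=1$, then $X_l\le X_{l-1}$, because $\pi_{f_l}$ is a matching.
- If $|U_l|\ge2$, then by (a), the conditioning in (c) fixes every term of $X_{l-1}$. So $\mathbb EX_l\le Cw^{1-|U_l|}\,\mathbb EX_{l-1}$.

Each step thus contributes a factor $Cw^{1-|U_l|}$, and each seed contributes a further factor $S/w$. Since $\sum_l(a-|U_l|)=|V|$,
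$$\mathbb EX_k\le C(S/w)^{t+1}\,w^{|V|-k(a-1)}.$$
The powers of $w$ cancel against those in (5). ∎

### 3.6 Putting Everything Together: Proof of Theorem 1

Lemmas 3.4 and 3.5 give $\mathrm{adv}(F)\le C\sqrt{(S/W)^{t+1}/W}$ for every $F\in\mathcal B$. By Lemma 3.3, this is $\Omega(1/W)$ for some $F$. Hence $S^{t+1}=\Omega(W^t)$. Since $S=O(s+\log N)$ and $W=\Theta(N)$, we get $s=\Omega(N^{1-1/(t+1)})$. ∎

## 4 Tight Bounds for Constraint Satisfaction Problems

Fix a family of satisfiable predicates $[q]^a\to\{0,1\}$. An instance $I$ is a hypergraph on $n$ variables whose edges, the constraints, are labeled by these predicates. Let $\mathrm{opt}(I)$ be the largest number of constraints satisfied by one assignment. An $\alpha$-approximation outputs a number in $[\alpha\cdot\mathrm{opt}(I),\mathrm{opt}(I)]$. Define
$$\alpha_{p,t}=\inf\left\{\frac{\mathrm{opt}(z_1)}{\mathrm{opt}(z_0)}\;:\;z_0\equiv_{p,t}z_1,\ z_0\ne0\right\}.$$

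**Theorem 2.** *For all $p,t\ge1$ and $\varepsilon>0$, there is a $p$-pass $(\alpha_{p,t}-\varepsilon)$-approximation with $\widetilde O(n^{1-1/t})$ space. Every $p$-pass $(\alpha_{p,t}+\varepsilon)$-approximation needs $\Omega(n^{1-1/(t+1)})$ space.*

For the lower bound, choose $z_0\equiv_{p,t}z_1$ with ratio below $\alpha_{p,t}+\varepsilon/2$. An input to NGP has optimum within $\eta N+O(1)$ of $N\,\mathrm{opt}(z_b)$. For small $\eta$, the approximation therefore reveals $b$, and Theorem 1 applies with $N=\Theta(n)$.

For the upper bound, we turn the input into a stamped instance with constantly many stamps, and estimate its pattern counts. The difficulty is that we cannot spend a pass on learning degrees. So the way we treat a constraint must depend only on the part of the stream that follows it.

### 4.1 Reducing to Constantly Many Stamps

Let $\eta>0$ be small. Constants in $O(\eta)$ below depend only on $a$ and $q$. Put $L=\lceil1/\eta\rceil$, and choose powers of two, in order, with
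$$d\ge\frac{2a\ln q}{\eta^2},\quad B\ge\frac{d2^L}{\eta},\quad T\ge\frac{B^2}{\eta^2},\quad K=B^T,\quad Q\ge\frac{Bd2^L}{\eta},\quad D\ge\frac{2^LdTK}{\eta}.$$

We may assume that the stream length is known within a factor of two. To arrange this, run all $O(\log n)$ guesses in parallel, abort those that exceed the space budget, and use the correct one at the end.

We subsample to $O(n/\eta^2)$ constraints. By a Chernoff bound and a union bound over the $q^n$ assignments, this changes the satisfiable fraction by $O(\eta)$ with probability $0.99$. We then repeat each constraint $D$ times. Call the resulting stream $I$ and its length $m=O(n)$.

The *rank* $\rho$ of an occurrence of a variable $v$ in a constraint $e$ is the number of constraints containing $v$ from $e$ to the end of the stream, including $e$. Choose one uniform offset $\xi\in\{0,\ldots,L-1\}$. The *class* $\ell$ and *bucket* $b\in[B]$ of an occurrence are defined by
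$$\ell\equiv\xi\pmod L,\qquad 2^\ell\le\rho<2^{\ell+L},\qquad b=B-\lfloor B\rho/2^{\ell+L}\rfloor.$$
Within a class, buckets do not decrease along the stream.

> **The stamped instance $I'$.**
> 1. Each constraint draws a uniform stamp $c\in[B]^T$, identified with $[K]$ in lexicographic order. The constraint is *balanced* if every digit occurs at least $T/(2B)$ times in $c$.
> 2. A balanced constraint makes an independent *proposal* for each of its variables $v$, each $b\in[B]$, and each of the $O(\log n)$ possible classes $\ell$ with $2^\ell\ge dTK$. It draws a uniform position $j$ with $c_j=b$ and a uniform $h\in[2^\ell/(dTB^{j-1})]$. It then proposes the *clone* $(v,\ell,j,c_{<j},h)$.
> 3. Each occurrence is replaced by the clone proposed for its true class and bucket.
> 4. A constraint is discarded if any of the following holds before anything is discarded:
>    - (i) it is unbalanced, or one of its occurrences has $2^\ell<dTK$;
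>    - (ii) a clone it uses is proposed by at least $Q$ later constraints;
>    - (iii) a clone it uses is used by a later constraint, with the same bucket.

Proposals do not depend on ranks, so they are known as soon as a constraint is read.

**Lemma 4.1.** *Adjacent constraints of $I'$ have distinct stamps, in the same order as in the stream. With probability at least $0.9$, we have $|\mathrm{opt}(I')-\mathrm{opt}(I)|=O(\eta m)$.*

*Proof.* Two surviving constraints that share a clone have different buckets, by (iii). Their stamps agree before position $j$ and show their buckets at position $j$. This proves the first statement.

**Few constraints are discarded.** A given proposal equals a given clone with probability at most
$$B^{-j}\cdot\frac{2B}{T}\cdot\frac{dTB^{j-1}}{2^\ell}=\frac{2d}{2^\ell}.$$
An occurrence of class $\ell$ is followed by fewer than $2^{\ell+L}$ occurrences of its variable, each making at most $B$ proposals of that class. By Markov's inequality, it triggers (ii) with probability at most $2Bd2^L/Q\le2\eta$. At most $2^{\ell+L}/B$ occurrences share its class and bucket, so it triggers (iii) with probability at most $2d2^L/B\le2\eta$.

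For (i), Chebyshev's inequality shows that a constraint is unbalanced with probability at most $4B^2/T=O(\eta)$. An occurrence with $2^\ell<dTK$ has rank below $\eta D$, whereas every variable that occurs has degree at least $D$.

So with probability $0.99$, only $O(\eta m)$ constraints are discarded. Giving each clone the value of its variable then shows $\mathrm{opt}(I')\ge\mathrm{opt}(I)-O(\eta m)$.

**The optimum does not grow.** Let $\ell_v$ be the class of the first occurrence of $v$. An occurrence of rank $\rho$ has a different class with probability at most $(1+\log_2(\deg(v)/\rho))/L$. The average of this over $\rho$ is at most $3/L$. So with probability $0.99$ over $\xi$, only $O(\eta m)$ constraints contain such an occurrence. Fix such an offset $\xi$.

Each class of $v$ has $2^\ell/d$ clones, and only classes with $2^\ell\le\deg(v)$ can be used. So at most $2am/d$ clones are usable. Fix an assignment $\psi$ to them.

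Let $g_v(j,c_{<j})$ be the distribution of $\psi(v,\ell_v,j,c_{<j},h)$ for uniform $h$, viewed as a vector in $\mathbb R^q$. If $v$ has no usable clones, take any fixed distribution. Define
$$\bar g_v(c)=\frac1T\sum_jg_v(j,c_{<j}),\qquad u_{v,b}(c)=\frac BT\sum_{j:\,c_j=b}g_v(j,c_{<j}).$$
For uniform $c$, the terms $(B\cdot\mathbf 1[c_j=b]-1)\,g_v(j,c_{<j})$ are martingale differences. Hence $\mathbb E\|u_{v,b}-\bar g_v\|_2^2\le B/T\le\eta^2$.

Given a balanced stamp $c$, an occurrence of class $\ell_v$ and bucket $b$ receives a value with distribution $u_{v,b}/\|u_{v,b}\|_1$. This is within $2\|u_{v,b}-\bar g_v\|_1$ of $\bar g_v$ in $\ell_1$ distance. The occurrences of one constraint receive independent values given $c$.

Compare this with a single random assignment to the original variables: draw one uniform $c$, then draw every $v$ independently from $\bar g_v(c)$. Consider a constraint whose occurrences all have the classes $\ell_v$. The probability that it passes (i) and is satisfied by $\psi$ exceeds the probability that this random assignment satisfies it by at most $O(\eta)$.

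So, in expectation, at most $\mathrm{opt}(I)+O(\eta m)$ constraints pass (i) and are satisfied by $\psi$. These events are independent across constraints. By Hoeffding's inequality, their number exceeds its mean by $\eta m$ with probability at most $\exp(-2\eta^2m)$. There are at most $q^{2am/d}\le\exp(\eta^2m)$ choices of $\psi$, and $m\ge D\ge\eta^{-3}$. A union bound finishes the proof. ∎

### 4.2 Exploring the Stamped Instance in $p$ Passes

Let $\mathcal P$ be the finite set of patterns with stamps in $[K]$ and seed number at most $t$.

**Lemma 4.2.** *For every constant $\theta>0$, all counts $\#F(I')$ with $F\in\mathcal P$ can be estimated within $\theta m$, with probability $0.9$, in $p$ passes over $I$ and $\widetilde O(n^{1-1/t})$ space.*

*Proof.* A *record* of a constraint $e$ is created at some moment when $e$ is read. It stores $e$ and its position, which determines its random choices. It also counts the occurrences of the variables of $e$ in the rest of that pass.

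In the first pass, sample each constraint with probability $\min\{1,Cm^{-1/t}\}$, and give it a record of depth 0.

A record of depth less than $pK$ keeps one queue for each clone its constraint proposes and for each pass from its creation onward. The queue holds records, of depth one greater, for the last $Q$ constraints that propose the clone and are read in that pass after the parent record was created. A record that leaves its queue is deleted together with its descendants.

Each record has $O(\log n)$ children and the depth is constant. So each sample costs polylogarithmic space, and with probability $0.99$ there are $O(m^{1-1/t})$ samples.

At the end, every remaining record of depth less than $pK$ reveals whether its constraint survives in $I'$, and with which clones. Its counters give the ranks, hence the clones, and decide (i). For a clone it uses, the queue from its creation pass is full exactly when (ii) holds for that clone. If the queue is not full, it lists all later proposers, and their counters decide (iii).

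Now let $e_0\prec e_1\prec\cdots$ be a chain in a schedule $\sigma$ of a subgraph of $I'$, with $e_0$ sampled. We claim that $e_i$ gets a record of depth $i$ by pass $\sigma(e_i)$, and that this record is never deleted. This holds for $i=0$. By Lemma 4.1, $e_{i+1}$ is read in pass $\sigma(e_{i+1})$ after the record of $e_i$ was created. It proposes their common clone, so it enters that queue. It survived (ii), so it never leaves. Chains have at most $pK$ edges, so all these depths are less than $pK$.

For each copy of a pattern of $\mathcal P$ in $I'$, choose an optimal schedule by a fixed rule depending only on that copy. We have shown that the algorithm can list exactly those copies whose seeds were all sampled. Since $I'$ has constant maximum degree, Fact A.2 gives the estimates. ∎

### 4.3 Proof of the Upper Bound in Theorem 2

Let $\hat o$ be the infimum of $\mathrm{opt}(z)$ over all mixtures $z$ with stamps in $[K]$ whose $\mathcal P$-counts are within $\theta m$ of the estimates. When the estimates are accurate, $[I']$ is such a mixture, so $\hat o\le\mathrm{opt}(I')$.

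For any such $z$, Fact 2.3(3) makes $z$ and $[I']$ equivalent by adding $O_K(\theta m)$ edges to each. By the definition of $\alpha_{p,t}$,
$$\hat o\ge\alpha_{p,t}\,\mathrm{opt}(I')-O_K(\theta m).$$
Choose $\theta$ so that the last term is at most $\eta m$. Subtract a suitable multiple of $\eta m$ from $\hat o$, rescale to the original stream length, and output the result.

A random assignment shows that $\mathrm{opt}(I)\ge q^{-a}m$. So by Lemma 4.1, the ratio is $\alpha_{p,t}-O(\eta)$, with probability more than $2/3$. ∎

**Is the hierarchy infinite?** It can be, in both parameters. Take the Boolean predicates $x=y$, $x=0$ and $x=1$ on pairs $(x,y)$. Rounding all variables at one random threshold shows that $\alpha_{\rm LP}=1$.

Let $P_{ij}$ be a path of $k=4pt$ constraints with alternating stamps. Its inner constraints are equalities, and its two end constraints force their inner variables to $i$ and $j$. Every proper connected subgraph misses an end, and the whole path needs at least $k/(4p-1)>t$ seeds. So $P_{00}+P_{11}\equiv_{p,t}P_{01}+P_{10}$, which gives
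$$\alpha_{p,t}\le1-\frac1{4pt}.$$
By [ABF26, FMW26a] and Theorem 2, $\alpha_{p,t}\to1$ when either $p$ or $t$ grows. Thus infinitely many space exponents occur for each $p$, and additional passes help infinitely often for each $t$.

**Optimality of Theorem 2?** The two bounds match up to polylogarithmic factors at every ratio below $\alpha_{\rm LP}$ other than the thresholds themselves, which we do not treat. The thresholds are infima over infinite families. Evaluating them for particular CSPs, and deciding whether they are computable, remain open.

## 5 Graph Streaming Tradeoffs

In this section, graphs are simple and have constant maximum degree $\Delta$. Their edges may carry directions, or labels from a finite set.

Exploration is now direct. In the first pass, sample each edge with probability $\min\{1,Cn^{-1/t}\}$ and store it at depth 0. Whenever an edge is read next to a stored edge whose depth is below a constant cutoff, store it one level deeper, keeping the smallest depth it has received. This takes $O(n^{1-1/t}\log n)$ space.

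Use stream positions as stamps. By induction along chains, every constant-size subgraph whose seeds are sampled gets stored. By Fact A.2, we can estimate within $\theta n$ the number of copies of any fixed graph that has seed number at most $t$ in every order.

### 5.1 Subgraph Counting

**Theorem 3.** *Let $H$ be a connected graph with at least one edge and maximum degree at most $\Delta$. Let $t$ be the maximum of $\mathrm{seed}_p$ over all orderings of its edges. For every small enough constant $\varepsilon>0$, estimating $\#H$ within $\varepsilon n$ in $p$ passes is possible in $O(n^{1-1/t}\log n)$ space and requires $\Omega(n^{1-1/t})$ space.*

*Proof.* The upper bound was just given. For the lower bound, assume $t\ge2$, and let $F$ be a stamping of $H$ with seed number $t$. Write $\partial F=z_1-z_0$ with $z_0,z_1\ge0$. By Fact 2.3(2), we have $z_0\equiv_{p,t-1}z_1$, while the counts of $H$ differ by 1. The noise contains $O(\eta N)$ copies of $H$. So for small $\eta$ and $\varepsilon$, the estimate solves NGP, and Theorem 1 applies. ∎

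### 5.2 Additive Parameters

Let $\mathcal G$ be the class of all graphs of maximum degree at most $\Delta$, or the class of planar ones. An *additive Lipschitz parameter* is an isomorphism-invariant function $f:\mathcal G\to\mathbb R$ that adds over disjoint unions and changes by at most 1 when an edge is deleted. By subtracting a multiple of $n$, we assume that isolated vertices contribute 0.

An *$(r,t)$-graph* is a connected graph with at most $t$ *center* edges such that every edge is at distance less than $r$ from a center. Define
$$\mathrm{gap}_{r,t}(f)=\tfrac12\sup|f(z_0)-f(z_1)|.$$
The supremum is over unstamped mixtures of graphs in $\mathcal G$ that have $|V(z_b)|\le1$ and equal counts of every $(r,t)$-graph.

**Theorem 4.** *Consider estimating $f$ within $\varepsilon n$ on $\mathcal G$ in $p$ passes. Let $\eta\in(0,1)$, and let $L=\lceil11\Delta p+\log_2(\Delta/\eta)\rceil$.*

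1. *If $\varepsilon>\mathrm{gap}_{p,t}(f)$, then $O(n^{1-1/t}\log n)$ space suffices.*
2. *If $\varepsilon<\mathrm{gap}_{2L,t}(f)-\eta$, then $\Omega(n^{1-1/(t+1)})$ space is necessary.*

*Proof.* (1) In a $(p,t)$-graph, schedule the edges at distance $i$ from the centers in pass $i+1$. Whatever the order, only centers can be seeds. So we can estimate the counts of all the finitely many $(p,t)$-graphs within $\theta n$.

Consider the $n$-vertex graphs of $\mathcal G$ that are consistent with the estimates. By Fact 2.3(3), their values of $f$ differ by at most $(2\,\mathrm{gap}_{p,t}(f)+O(\theta))n$. For small $\theta$, the midpoint of their range is a valid output.

(2) Take $z_0,z_1$ as in the definition of $\mathrm{gap}_{2L,t}$, with $|f(z_0)-f(z_1)|>2(\varepsilon+\eta)$. In each of their graphs, draw independent uniform stamps from $[K]$, where $K\ge2\Delta^2/\eta$. Then simultaneously delete every edge that either

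- has the same stamp as an adjacent edge, or
- starts a sequence of $L$ distinct, consecutively adjacent edges whose stamps form at most $p$ increasing runs.

A fixed sequence has the latter property with probability at most $p^L/L!$, and an edge starts at most $(2\Delta)^L$ sequences. So an edge is deleted with probability at most
$$2\Delta/K+(2\mathrm e\Delta p/L)^L\le2\eta/\Delta.$$
Let $z_b'$ be the expected stamped mixture that results. Since $z_b$ has at most $\Delta/2$ edges, $|f(z_b')-f(z_b)|\le\eta$. Hence $|f(z_0')-f(z_1')|>2\varepsilon$.

We claim that $z_0'\equiv_{p,t}z_1'$. Let $F$ have seed number at most $t$ and occur in one of them. No chain of $L$ edges survives, so the underlying graph of $F$ is an $(L,t)$-graph.

For a copy $A$ of this graph inside a graph $B$, let $\phi(A,B)$ be the probability that the process, run on $B$, leaves $A$ as a copy of $F$. By inclusion–exclusion,
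$$\phi(A,G)=\sum_{A\subseteq B\subseteq G}\psi(A,B),\qquad\text{where}\quad\psi(A,B)=\sum_{A\subseteq B'\subseteq B}(-1)^{|B\setminus B'|}\phi(A,B').$$
If $B$ has an edge at distance at least $L$ from $A$ within $B$, that edge never affects $\phi(A,B')$, and so $\psi(A,B)=0$. Otherwise $B$ is a $(2L,t)$-graph. Summing over $A$ expresses the expected count of $F$ as a fixed linear combination of counts of $(2L,t)$-graphs. These counts agree on $z_0$ and $z_1$, which proves the claim.

Apply Theorem 1 with a small noise parameter $\eta'$ and $N=\lfloor n/(1+\eta')\rfloor$. The inputs lie in $\mathcal G$, and their values of $f$ in the two cases differ by more than $2\varepsilon n$. ∎

**Optimality of Theorem 4?** Let $\rho_t(\varepsilon)$ be the least $r$ with $\mathrm{gap}_{r,t}(f)<\varepsilon$. Fix any $\kappa\in[0,1)$, and put $t=\lfloor1/(1-\kappa)\rfloor$. Let $p^*$ be the least constant number of passes that achieves error $\varepsilon n$ in $\widetilde O(n^\kappa)$ space, or $\infty$ if there is none. Taking $\eta=\varepsilon/2$ gives
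$$\frac{\rho_t(2\varepsilon)-O(\log(\Delta/\varepsilon))}{22\Delta}\;\le\;p^*\;\le\;\rho_t(\varepsilon).$$
This completes Result 3. Unlike Theorems 2 and 3, this statement does not determine the number of passes exactly. We do not know whether an exact classification holds for all additive parameters.

## Appendix A: Basic Tools from Probability

**Fact A.1.** *Suppose $S\ge\log_2W$.*

1. *A light variable is $O(S)$ except with negligible probability, and its conditional expectations are light. A variable that always equals one of $2^{O(S)}$ fixed variables, all light with the same constant, is light.*
2. *If $x$ is a uniform sign vector and $P$ is an orthogonal projection of rank at most $S$, then $\|Px\|^2$ is light.*
3. *If $\pi$ is a uniform matching in $[w]^u$, where $u$ is constant, and $\mathcal H\subseteq[w]^u$ has size at most $Sw^{u-1}$, then $|\pi\cap\mathcal H|$ is light.*

*Proof.* The three claims in (1) follow from Markov's inequality, Jensen's inequality, and summing exponential moments, respectively.

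For (2), let $g$ be a standard Gaussian vector. Then
$$\mathbb E_x\exp(\|Px\|^2/4)=\mathbb E_g\mathbb E_x\exp(\langle Pg,x\rangle/\sqrt2)\le\mathbb E_g\exp(\|Pg\|^2/4)\le2^{S/2}.$$

For (3), any $\ell\le w$ given tuples all lie in $\pi$ with probability at most $(w(w-1)\cdots(w-\ell+1))^{1-u}\le(\mathrm e/w)^{\ell(u-1)}$. So $Y=|\pi\cap\mathcal H|$ satisfies $\mathbb E\,2^Y=\sum_\ell\mathbb E\binom Y\ell\le\exp(\mathrm e^{u-1}S)$. ∎

**Fact A.2.** *Consider a hypergraph with $O(M)$ edges and constant maximum degree. Let $\mathcal C$ be a family of connected subgraphs of constant size, each with between 1 and $t$ designated seeds. Sample edges independently with probability $\beta=\min\{1,C_0M^{-1/t}\}$. Sum $\beta^{-(\text{number of seeds})}$ over the members of $\mathcal C$ whose seeds are all sampled. For any constant $\theta>0$ and a large enough constant $C_0$, this sum is within $\theta M$ of $|\mathcal C|$ with probability at least $1-\theta$.*

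*Proof.* The sum is unbiased, and it is exact if $\beta=1$. There are $O(M)$ members. Each shares an edge with $O(1)$ others, and each term has variance at most $\beta^{-t}$. So for $\beta<1$ the variance is $O(M\beta^{-t})=O(M^2/C_0^t)$. Apply Chebyshev's inequality. ∎

## Appendix B: A Technical Comparison with Earlier Work

From [AN21] we take the use of noise and a hybrid argument to isolate one component. That paper then applies an XOR lemma along a path, losing a constant factor in the exponent. Our Steps two and three replace the XOR lemma and apply to any pattern.

Parities on the edges of a subgraph were used in [KKP18] to settle subgraph counting for linear sketches. Theorem 3 is a multi-pass, insertion-only counterpart of that result. Step one shows that such parity problems generate all gap counting problems. It is reminiscent of the principle from [CDM17] that a linear combination of counts is as hard as its hardest term.

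Removing high-variance directions before a martingale step is an idea of [GSTW23]. Our notes are never sent, which is why one removal per turn suffices. The heavy tuples of Step three play a role similar to the exposed edges of [FMW26a, FMW26b]. Recording the time at which each tuple is discovered is what gives the exact exponent.

The clones of Section 4 build on Trevisan's degree reduction [Tre01]. Sampling local pieces and rescaling them follows [SSSV25, ABF26]. The additions here are that our reduction looks only at the remainder of the stream and produces constantly many stamps, consistent with the stream order. These two properties let the algorithm use exactly as many passes and seeds as the lower bound allows.
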